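\documentclass[a4paper,reqno,11pt]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{openproblem}{Open Problem}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\st}{\: :\:}
\newcommand{\R}{\mathbf{R}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\realpart}{Re}

\title[Cocanceling operators and the Dunford--Pettis property]
{Cocanceling operators, the Dunford--Pettis property and Hilbertian subspaces of $W^{1,1}$}
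\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Sobolev space \(W^{k,1}(\T^n)\) is shown to fail the Dunford--Pettis property for all \(n \ge 2\) and \(k \ge 1\). The space \(W^{1,1}(\T^n)\) contains a complemented copy of \(\ell^2\) if and only if \(n \ge 4\); when \(n \le 3\), its reflexive complemented subspaces are all finite-dimensional. The constructions rest on an inequality of Paley type,
\[
 \Bigl(\sum_{j} \Bigl\lvert \int_{\T^n} f \cdot b_j \Bigr\rvert^q\Bigr)^{1/q} \le C \norm{f}_{L^1},
\]
for vector fields \(f\) annihilated by a cocanceling operator. Here \((b_j)\) is a bounded orthonormal sequence of such fields, and \(q\) depends on a quantitative form of the cocancellation condition. We also characterize the elliptic operators whose \(L^1\) Sobolev space has the Dunford--Pettis property.
\end{abstract}

\maketitle
\tableofcontents

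\section{Introduction}

\subsection{Subspaces of $L^1$ defined by differential constraints}
A Banach space \(X\) has the \emph{Dunford--Pettis property} if \(\lambda_j(f_j) \to 0\) for all weakly null sequences \((f_j)\) in \(X\) and \((\lambda_j)\) in \(X^*\). The spaces \(L^1\) and \(C(K)\) have this property. It passes to complemented subspaces, and no infinite-dimensional reflexive space has it.

A differential constraint can destroy the property. For the Cauchy--Riemann equation this follows from a classical inequality.

\begin{theorem}[R.\thinspace E.\thinspace A.\thinspace C.\thinspace Paley, 1933 \cite{Paley}]
For every \(f\) in the Hardy space \(H^1(\T)\),
\[
 \Bigl(\sum_{j \ge 0} \abs{\widehat{f}(2^j)}^2\Bigr)^{1/2} \le C \norm{f}_{L^1}.
\]
In particular, \(H^1(\T)\) contains a complemented copy of \(\ell^2\).
\end{theorem}

The Sobolev space \(W^{k,1}(\T^n)\) on the torus \(\T^n = \R^n/\Z^n\) is another such space: up to constants, \(u \mapsto D^k u\) identifies it with a subspace of a vector-valued \(L^1\) space. It is isomorphic to \(L^1\) when \(n = 1\), and we ask which of the two behaviours prevails when \(n \ge 2\).

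\subsection{Known results}
S.\thinspace V.\thinspace Kislyakov \cite{Kislyakov} used the limiting Sobolev embedding to show that \(W^{1,1}(\T^2)\) is not isomorphic to \(L^1\). A.\thinspace Pe\l czy\'nski and M.\thinspace Wojciechowski \cite{PW2002} proved that for \(n \ge 2\) the space \(W^{k,1}\) is not isomorphic to a complemented subspace of a Banach lattice. These results do not decide the Dunford--Pettis property. Indeed, \(C^k(\T^n)\) differs from \(C(K)\) in a similar way, and yet J.\thinspace Bourgain \cite{Bourgain} proved that it has the property. See also the recent work of F.\thinspace Mason \cite{Mason} on Lipschitz-free spaces over \(\R^n\).

The results closest to ours concern translation-invariant projections. Pe\l czy\'nski and Wojciechowski \cite{PW1992} determined which \emph{anisotropic} Sobolev spaces admit such a projection onto an infinite-dimensional Hilbertian subspace. The classical spaces \(W^{k,1}(\T^n)\) admit none (see also \cite{Wojciechowski} and the survey \cite{PW2003}). This leaves two questions, to which we know of no earlier answer in any dimension \(n \ge 2\). Does \(W^{k,1}(\T^n)\) have the Dunford--Pettis property? Does it contain a complemented copy of \(\ell^2\) once the invariance is dropped?

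\subsection{The Dunford--Pettis property and Hilbertian subspaces}
The first answer is negative in every dimension.

\begin{theorem}
\label{theoremDP}
If \(n \ge 2\) and \(k \ge 1\), then \(W^{k,1}(\T^n)\) does not have the Dunford--Pettis property.
\end{theorem}

The second answer depends on the dimension.

\begin{theorem}
\label{theoremHilbert}
If \(n \ge 4\) and \(k \ge 1\), then \(W^{k,1}(\T^n)\) has a complemented subspace isomorphic to \(\ell^2\). If \(n \le 3\), then every reflexive complemented subspace of \(W^{1,1}(\T^n)\) is finite-dimensional.
\end{theorem}

Theorem~\ref{theoremDP} is a particular case of a statement on elliptic operators. In the sequel \(V\), \(E\) and \(F\) are finite-dimensional Euclidean spaces, and all differential operators are linear and homogeneous, with constant real coefficients and positive order. An operator \(A(D)\) from \(V\) to \(E\) is \emph{elliptic} when \(A(\xi)\) is injective for each \(\xi \ne 0\). We let \(\dot{W}^{A,1}(\T^n)\) be the closure of \(A(D)[C^\infty(\T^n; V)]\) in \(L^1(\T^n; E)\).

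\begin{theorem}
\label{theoremElliptic}
Let \(A(D)\) be an elliptic operator on \(\R^n\) from \(V\) to \(E\). The space \(\dot{W}^{A,1}(\T^n)\) has the Dunford--Pettis property if and only if \(A(\xi)[V]\) does not depend on \(\xi \in \R^n \setminus \{0\}\).
\end{theorem}

\subsection{Paley inequalities and cocanceling operators}
We follow the strategy by which J.\thinspace Van Schaftingen \cite{VS} characterized the limiting Sobolev inequalities for vector fields, extending results of J.\thinspace Bourgain and H.\thinspace Brezis \cite{BB2003,BB2007}. The range of \(A(D)\) is described as the kernel of an operator \(L(D)\) from \(E\) to \(F\), and one works in the space
\[
 X_L = \{ f \in L^1(\T^n; E) \st L(D) f = 0 \}.
\]
The decisive condition in \cite{VS} is that \(L(D)\) be \emph{cocanceling}, that is, \(\bigcap_{\xi \ne 0} \ker L(\xi) = \{0\}\). We need to measure how strongly it holds.

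\begin{definition}
The operator \(L(D)\) is \emph{cocanceling with exponent \(s > 0\)} if there exists \(C\) such that for every unit vector \(e \in E\) and every \(t > 0\),
\[
 \mathcal{H}^{n-1}\bigl(\{\xi \in \mathbf{S}^{n-1} \st \abs{L(\xi)[e]} \le t\}\bigr) \le C t^s.
\]
\end{definition}

Every cocanceling operator has an exponent, and the exponent for \(k\)-th order derivatives is \(n-1\) (section~\ref{sectionExponent}).

\begin{theorem}
\label{theoremPaley}
Let \(L(D)\) be cocanceling with exponent \(s\), and assume that \(\ker L(\xi) \ne \{0\}\) for every \(\xi \in \R^n\). Let \(q \in [2, \infty)\) satisfy \(q > 4/s\). There exist trigonometric polynomials \(b_j \in X_L\) with mean zero, orthonormal in \(L^2\) and uniformly bounded in \(L^\infty\), such that for every \(f \in X_L\),
\begin{equation}
\label{ineqPaley}
 \Bigl(\sum_{j \ge 1} \Bigl\lvert \int_{\T^n} f \cdot b_j \Bigr\rvert^q\Bigr)^{1/q} \le C \norm{f}_{L^1}.
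\end{equation}
\end{theorem}

By duality, \eqref{ineqPaley} asks for a bounded field that acts on \(X_L\) like \(\sum_j a_j b_j\). We add the terms one at a time. Each term is first corrected by a field in the range of \(L(D)^*\), so that it becomes almost orthogonal at every point to the sum already built. To make a field orthogonal to \(e\), one has to divide its Fourier coefficients by \(\abs{L(\xi)[e]}\). Cocancellation ensures that this quantity is rarely small. When \(s > 2\) its inverse is square integrable on the sphere, which for the gradient means that \(n \ge 4\).

Several ingredients are classical. Nonlinear recursions were used by J.\thinspace Fournier \cite{Fournier} for the dual form of Paley's theorem and by Bourgain and Brezis \cite{BB2003} for the divergence equation. Orthogonal corrections at increasing frequencies go back to J.\thinspace Nash \cite{Nash}. The polynomials \(b_j\) are found by E.\thinspace Gluskin's Gaussian method \cite{Gluskin}. That constrained \(L^1\) estimates are governed by fields with almost constant direction is a theme of \cite{ASW,Stolyarov}. For the gradient in the plane, the threshold \(q = 4\) corresponds to the exponent \(3/4\) in the matching theorem of T.\thinspace Leighton and P.\thinspace Shor \cite{LS}, which we do not use.

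Theorem~\ref{theoremPaley} is proved in section~\ref{sectionPaley}. Theorems~\ref{theoremDP} and \ref{theoremElliptic} and the first part of theorem~\ref{theoremHilbert} are deduced in section~\ref{sectionConsequences}. The second part of theorem~\ref{theoremHilbert} is proved independently in section~\ref{sectionNecessity}.

\section{The exponent of a cocanceling operator}
\label{sectionExponent}

\subsection{Existence of an exponent}

\begin{proposition}
\label{propositionExponent}
A cocanceling operator of order \(r\) is cocanceling with exponent \(1/r\).
\end{proposition}

\begin{proof}
Write \(L(\xi) = \sum_{\abs{\alpha} = r} \xi^\alpha L_\alpha\). By \cite[lemma 2.5]{VS}, there are linear maps \(K_\alpha\) with \(\sum_\alpha K_\alpha \circ L_\alpha = \id\). Hence for each unit vector \(e\), some coordinate \(p\) of the polynomial \(\xi \mapsto L(\xi)[e]\) satisfies \(\sup_{B_1} \abs{p} \ge c\), with \(c > 0\) independent of \(e\). The Remez-type inequality of \cite{BG} states that for real polynomials of degree at most \(r\),
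\[
 \abs{\{\xi \in B_1 \st \abs{p(\xi)} \le t\}} \le C \bigl(t/\sup\nolimits_{B_1} \abs{p}\bigr)^{1/r}.
\]
By homogeneity, the set on the left contains the cone over \(\{\xi \in \mathbf{S}^{n-1} \st \abs{L(\xi)[e]} \le t\}\). The conclusion follows.
\end{proof}

\subsection{Compatibility conditions}
If \(A(D)\) is elliptic, there is an operator \(L(D)\) such that \(\ker L(\xi) = A(\xi)[V]\) for every \(\xi \ne 0\) \cite[proposition 4.2 and remark 4.1]{VS}. Approximation by Fej\'er means then shows that
\begin{equation}
\label{eqCompatibility}
 \dot{W}^{A,1}(\T^n) = \Bigl\{ f \in X_L \st \int_{\T^n} f = 0 \Bigr\}.
\end{equation}
For \(A(D) = D^k\), the space \(E\) consists of the symmetric \(k\)-tensors, and we can take
\begin{equation}
\label{eqLk}
 L(\xi)[e] = \abs{\xi}^{2k} e - (\xi^{\otimes k} \cdot e)\, \xi^{\otimes k}.
\end{equation}
By the Poincar\'e inequality, \(W^{k,1}(\T^n)\) is isomorphic to \(\R \oplus \dot{W}^{D^k,1}(\T^n)\).

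\begin{proposition}
\label{propositionGradient}
If \(n \ge 2\), the operator \eqref{eqLk} is cocanceling with exponent \(n-1\).
\end{proposition}

\begin{proof}
For unit vectors \(\xi\) and \(e\), the number \(\abs{L(\xi)[e]}\) is the sine of the angle between the lines \(\R e\) and \(\R \xi^{\otimes k}\). If \(\abs{L(\xi)[e]} \le t\) and \(\abs{L(\zeta)[e]} \le t\) with \(\abs{\xi} = \abs{\zeta} = 1\), then
\[
 1 - (\xi \cdot \zeta)^2 \le 1 - (\xi \cdot \zeta)^{2k} \le 4 t^2.
\]
The sublevel set thus lies in two spherical caps of radius \(Ct\).
\end{proof}

\section{Proof of the Paley inequality}
\label{sectionPaley}

We first construct polynomials that remain small under many Fourier multipliers (section~\ref{sectionFlat}). We then build the corrected fields (section~\ref{sectionCorrectors}) and add them up (section~\ref{sectionIteration}).

\subsection{Flat polynomials}
\label{sectionFlat}
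Let \(\Omega \subset \R^n\) be a closed unit cube with integer vertices. For \(N \ge 1\), let \(\Lambda_N = \Z^n \cap N\Omega\) and \(K = (N+1)^n\). Given \(c \in \R^{\Lambda_N}\) and a scalar or vector function \(m\) on \(\Omega\), we set
\[
 S_c[m](x) = K^{-1/2} \sum_{\xi \in \Lambda_N} c_\xi\, m(\xi/N)\, e^{2\pi i \xi \cdot x}.
\]

\begin{lemma}
\label{lemmaFlat}
There exist \(c_0, C > 0\), depending only on \(n\), with the following property. For any \(m_1, \dotsc, m_I \in C(\Omega; \R)\), there are \(N\) and \(c \in \R^{\Lambda_N}\) such that \(\abs{c}^2 \ge c_0 K\) and, for each \(i\),
\[
 \norm{S_c[m_i]}_{L^\infty} \le C \sqrt{\log (i+2)}\, \norm{m_i}_{L^2(\Omega)}.
\]
\end{lemma}

\begin{proof}
Take \(N\) so large that \(K^{-1} \sum_{\xi \in \Lambda_N} m_i(\xi/N)^2 \le 4 \norm{m_i}_{L^2(\Omega)}^2\) for each \(i\). By Bernstein's inequality, there is a set \(\Gamma \subset \T^n\) with at most \(C_1 K\) points such that \(\norm{p}_{L^\infty} \le 2 \max_\Gamma \abs{p}\) whenever \(p\) has spectrum in \(\Lambda_N\).

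Let \(c\) be a standard Gaussian vector. For \(x \in \Gamma\), the real and imaginary parts of \(S_c[m_i](x)\) are centered Gaussian variables with standard deviation at most \(2\norm{m_i}_{L^2}\). Each of them exceeds \(4\sqrt{\log(i+2)}\norm{m_i}_{L^2}\) in absolute value with probability at most \((i+2)^{-2}\). By \v{S}id\'ak's inequality \cite{Sidak}, the Gaussian measure of an intersection of symmetric slabs is at least the product of their measures. Therefore all these bounds hold simultaneously with probability at least
\[
 \prod_{i \ge 1} \bigl(1 - (i+2)^{-2}\bigr)^{2 C_1 K} \ge 2^{-2 C_1 K}.
\]
On the other hand, \(\abs{c}^2 < c_0 K\) has probability at most \((e c_0)^{K/2}\). It suffices to take \(c_0\) such that \((e c_0)^{1/2} < 2^{-2C_1}\).
\end{proof}

Fix \(\chi \in C^\infty_c(\R^n)\) equal to \(1\) on \(\Omega\). If \(m\) is smooth on \(\R^n\), then
\[
 S_c[m](x) = \int_{\R^n} \widehat{\chi m}(t)\, S_c[1](x + t/N)\, dt,
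\]
and hence
\begin{equation}
\label{ineqWiener}
 \norm{S_c[m]}_{L^\infty} \le C \norm{\chi m}_{C^{n+1}} \norm{S_c[1]}_{L^\infty}.
\end{equation}

\subsection{Almost orthogonal corrections}
\label{sectionCorrectors}

\begin{proposition}
\label{propositionBlocks}
Let \(L(D)\) be as in theorem~\ref{theoremPaley}, and let \(\sigma \in (0, 1]\) satisfy \(2\sigma < s\). There exists \(C > 0\) such that for every \(j \in \N\) one can find
\begin{itemize}
\item a trigonometric polynomial \(b \in X_L\) with mean zero, \(\norm{b}_{L^2} = 1\) and \(\norm{b}_{L^\infty} \le C\),
\item a finite set \(\Lambda \subset \Z^n\) and functions \(\varphi_{\ell, \xi} \in C^\infty(E; F)\), for \(\ell \in \{0, \dotsc, j\}\) and \(\xi \in \Lambda\),
\end{itemize}
for which the functions
\begin{equation}
\label{eqBeta}
 \beta_\ell(y, x) = b(x) + \realpart \sum_{\xi \in \Lambda} L(\xi)^*[\varphi_{\ell, \xi}(y)]\, e^{2\pi i \xi \cdot x}
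\end{equation}
satisfy, for all \(x \in \T^n\) and \(y \in E\),
\begin{align}
\label{ineqSize}
 \abs{\beta_\ell(y, x)} &\le C\, 2^{\ell(1-\sigma)}, \\
\label{ineqOrthogonal}
 \abs{y \cdot \beta_\ell(y, x)} &\le C\, 2^{-\ell\sigma} \abs{y} \qquad \text{if } \abs{y} \ge \tfrac14.
\end{align}
\end{proposition}

\begin{proof}
Decreasing \(s\) if necessary, we can assume that \(2\sigma < s < 4\). Since \(L(\xi)\) is never injective, it has a nontrivial kernel over the field of rational functions. Clearing denominators and taking a homogeneous component, we get a homogeneous polynomial map \(w : \R^n \to E\), not identically zero, with \(L(\xi)[w(\xi)] = 0\). We choose the cube \(\Omega\) inside \(\{\xi_1 > 0\}\) and such that \(w\) does not vanish on it. The constants below do not depend on \(j\).

\emph{Step 1: the symbols.} For \(e \in E\) and \(\delta \in (0, 2]\), define
\[
 B_{e, \delta}(\xi) = w(\xi) - \frac{e \cdot w(\xi)}{\abs{L(\xi)[e]}^2 + \delta^2}\, L(\xi)^* L(\xi)[e].
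\]
Let \(\abs{e} = 1\) and \(d(\xi) = \abs{L(\xi)[e]}\). On \(\Omega\) we have
\[
 e \cdot B_{e, \delta} = \frac{\delta^2\, e \cdot w}{d^2 + \delta^2},
 \qquad
 \abs{B_{e, \delta} - B_{e, 2\delta}} \le \frac{C d\, \delta^2}{(d^2 + \delta^2)(d^2 + 4\delta^2)} \le \frac{C\delta}{d^2 + \delta^2}.
\]
Since \(\Omega\) is compact and avoids the origin, \(\abs{\Omega \cap \{d \le t\}} \le C t^s\). Splitting \(\Omega\) according to the size of \(d/\delta\) and using \(s < 4\), we get
\[
 \int_\Omega \frac{\delta^4}{(d^2 + \delta^2)^2} \le C \sum_{i \ge 0} 2^{-4i} (2^i \delta)^s \le C \delta^s.
\]
Therefore, for \(\delta \le 1\),
\begin{equation}
\label{ineqL2}
 \norm{e \cdot B_{e, \delta}}_{L^2(\Omega)} + \delta \norm{B_{e, \delta} - B_{e, 2\delta}}_{L^2(\Omega)} \le C \delta^{s/2}.
\end{equation}
Moreover, for \(\abs{e} \le 1\) and \(\xi \in \supp \chi\), the derivatives of \(B_{e, \delta}(\xi)\) in \((e, \xi)\) of order at most \(n+2\) are bounded by \(C\delta^{-2n-6}\).

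\emph{Step 2: the coefficients.} For \(\ell \in \{0, \dotsc, j\}\), let \(\mathcal{N}_\ell\) be a \(2^{-\ell(2n+8)}\)-net in the unit sphere of \(E\), with at most \(C 2^{C\ell}\) points. We apply lemma~\ref{lemmaFlat} to the following list. It starts with \(m_1 = 1\). It continues, for \(\ell = 0, 1, \dotsc, j\) in this order, with the functions \(e \cdot B_{e, \delta}\) and the coordinates of \(B_{e, \delta} - B_{e, 2\delta}\), where \(\delta = 2^{-\ell}\) and \(e \in \mathcal{N}_\ell\). The index \(i\) of a function of level \(\ell\) satisfies \(\log(i+2) \le C(\ell+1)\).

We obtain \(N\) and \(c\) such that \(\norm{S_c[1]}_{L^\infty} \le C\) and, by \eqref{ineqL2},
\begin{equation}
\label{ineqLinfty}
 \norm{S_c[e \cdot B_{e, \delta}]}_{L^\infty} + \delta \norm{S_c[B_{e, \delta} - B_{e, 2\delta}]}_{L^\infty} \le C \sqrt{\ell+1}\, \delta^{s/2}
\end{equation}
for \(\delta = 2^{-\ell}\) and \(e \in \mathcal{N}_\ell\). By \eqref{ineqWiener} and the bound on the derivatives, moving \(e\) by at most \(\delta^{2n+8}\) changes the left-hand side by at most \(C\delta^2\). Since \(s < 4\), the inequality \eqref{ineqLinfty} holds for every unit vector \(e\).

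Again by \eqref{ineqWiener}, the polynomials \(S_c[w]\) and \(S_c[B_{e, 2}]\) are uniformly bounded. As \(\sigma \le 1\) and \(\sigma < s/2\), a telescoping sum gives
\begin{equation}
\label{ineqTelescope}
\begin{split}
 \norm{S_c[B_{e, 2^{-\ell}}]}_{L^\infty} &\le C + C \sum_{i=0}^{\ell} \sqrt{i+1}\, 2^{i(1 - s/2)} \le C\, 2^{\ell(1-\sigma)}, \\
 \norm{S_c[e \cdot B_{e, 2^{-\ell}}]}_{L^\infty} &\le C\, 2^{-\ell\sigma}.
\end{split}
\end{equation}

\emph{Step 3: conclusion.} Let \(b = \realpart S_c[w]\). By homogeneity, \(L(D) b = 0\). Since \(\Lambda_N\) and \(-\Lambda_N\) are disjoint, \(b\) has mean zero and
\[
 \norm{b}_{L^2}^2 = \frac{1}{2K} \sum_{\xi \in \Lambda_N} c_\xi^2\, \abs{w(\xi/N)}^2 \ge \frac{c_0}{2} \min_\Omega \abs{w}^2.
\]
Multiplying \(c\) by a bounded factor, we can thus assume that \(\norm{b}_{L^2} = 1\). Choose \(\theta \in C^\infty(E; [0, 1])\) vanishing near \(0\) and equal to \(1\) when \(\abs{y} \ge \frac14\), and set
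\[
 \beta_\ell(y, \cdot) = (1 - \theta(y))\, b + \theta(y) \realpart S_c[B_{y/\abs{y}, 2^{-\ell}}].
\]
This function has the form \eqref{eqBeta}, and \eqref{ineqTelescope} yields \eqref{ineqSize} and \eqref{ineqOrthogonal}.
\end{proof}

At high frequency, the correction in \eqref{eqBeta} is almost invisible to \(X_L\), even when \(y\) depends on \(x\).

\begin{lemma}
\label{lemmaFreezing}
Let \(L(D)\) have order \(r\), let \(\beta_\ell\) be given by \eqref{eqBeta}, and let \(R > 0\). There exists \(C\) such that if \(Y \in C^r(\T^n; E)\) with \(\norm{Y}_{C^r} \le R\), if \(M \ge 1\) is an integer and if \(f \in X_L\), then
\[
 \Bigl\lvert \int_{\T^n} f(x) \cdot \bigl(\beta_\ell(Y(x), Mx) - b(Mx)\bigr)\, dx \Bigr\rvert \le \frac{C}{M} \norm{f}_{L^1}.
\]
\end{lemma}

\begin{proof}
By the Leibniz rule, for each \(\xi \in \Lambda\),
\[
 (2\pi i M)^{-r} \sum_{\abs{\alpha} = r} L_\alpha^*\, \partial^\alpha \bigl(\varphi_{\ell, \xi}(Y)\, e^{2\pi i M \xi \cdot x}\bigr)
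 = L(\xi)^*[\varphi_{\ell, \xi}(Y)]\, e^{2\pi i M \xi \cdot x} + O(M^{-1})
\]
uniformly on \(\T^n\). Since \(L(D) f = 0\), the integral of \(f\) against the left-hand side vanishes.
\end{proof}

\subsection{The iteration}
\label{sectionIteration}

\begin{proof}[Proof of theorem~\ref{theoremPaley}]
Let \(\sigma = 2/q\), so that \(\sigma \le 1\) and \(2\sigma < s\). Let \(p = 2/(2-\sigma)\) be the conjugate exponent of \(q\). For each \(j \ge 1\), let \(b^j\) and \(\beta^j_0, \dotsc, \beta^j_j\) be given by proposition~\ref{propositionBlocks}, with a constant \(C_1\) independent of \(j\). We will take \(b_j(x) = b^j(M_j x)\) for suitable integers \(M_j\). The number \(\varepsilon \in (0, 1)\) will be fixed below in terms of \(C_1\) and \(\sigma\) only.

Let \(a\) belong to the unit ball of \(\ell^p\). Let \(\ell_j\) be the largest \(\ell \in \{0, \dotsc, j\}\) such that \(2^{-\ell} \ge \abs{a_j}^{p/2}\). Then \(2^{-\ell_j} \le 2\abs{a_j}^{p/2} + 2^{-j}\). Since \((2-\sigma)p/2 = 1\), it follows that
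\begin{equation}
\label{ineqChoice}
 \abs{a_j}\, 2^{\ell_j(1-\sigma)} \le \abs{a_j}^{p/2},
 \qquad
 \abs{a_j}\, 2^{-\ell_j \sigma} \le 2\abs{a_j}^p + 2^{-j\sigma}.
\end{equation}
Define \(Y_0 = 0\) and
\[
 Y_j(x) = Y_{j-1}(x) + \varepsilon a_j\, \beta^j_{\ell_j}\bigl(Y_{j-1}(x), M_j x\bigr).
\]

\emph{Choice of the frequencies.} Assume that \(M_1, \dotsc, M_{j-1}\) have been chosen. The field \(Y_{j-1}\) is built from finitely many fixed smooth functions, so it is bounded in \(C^r\) uniformly with respect to \(a\). By lemma~\ref{lemmaFreezing}, we can choose \(M_j\), \emph{independently of \(a\)}, such that for every \(f \in X_L\),
\begin{equation}
\label{ineqError}
 \Bigl\lvert \int_{\T^n} f \cdot (Y_j - Y_{j-1} - \varepsilon a_j b_j) \Bigr\rvert \le \varepsilon\, 2^{-j} \norm{f}_{L^1}.
\end{equation}
We also take \(M_j\) so large that the spectrum of \(b_j\) is disjoint from those of \(b_1, \dotsc, b_{j-1}\). The sequence \((b_j)\) is then orthonormal.

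\emph{Uniform bound.} Let \(\eta_j = \abs{a_j}^p + 2^{-j\sigma}\) and \(C_2 = 4C_1 + C_1^2\). Fix \(\varepsilon\) such that \(C_1 \varepsilon \le \frac14\) and \(C_2 \varepsilon\, (1 + \sum_{j \ge 1} 2^{-j\sigma}) \le \frac34\). We claim that
\begin{equation}
\label{ineqInduction}
 \abs{Y_j(x)}^2 \le \tfrac14 + C_2 \varepsilon \sum_{i=1}^j \eta_i \le 1.
\end{equation}
Assume that this holds for \(j-1\). By \eqref{ineqSize} and \eqref{ineqChoice},
\[
 \abs{Y_j - Y_{j-1}} \le C_1 \varepsilon \abs{a_j}^{p/2}.
\]
If \(\abs{Y_{j-1}(x)} < \frac14\), then \(\abs{Y_j(x)} \le \frac12\). Otherwise \(\frac14 \le \abs{Y_{j-1}(x)} \le 1\), and \eqref{ineqOrthogonal} and \eqref{ineqChoice} give
\[
 \abs{Y_j(x)}^2 \le \abs{Y_{j-1}(x)}^2 + 4 C_1 \varepsilon \eta_j + C_1^2 \varepsilon^2 \abs{a_j}^p \le \abs{Y_{j-1}(x)}^2 + C_2 \varepsilon \eta_j.
\]
In both cases \eqref{ineqInduction} follows.

Summing \eqref{ineqError} and using \eqref{ineqInduction}, we find for every \(J \ge 1\) and \(f \in X_L\) that
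\[
 \varepsilon \Bigl\lvert \sum_{j=1}^J a_j \int_{\T^n} f \cdot b_j \Bigr\rvert \le (1 + \varepsilon) \norm{f}_{L^1}.
\]
The supremum over \(a\) and \(J\) gives \eqref{ineqPaley}.
\end{proof}

\section{Consequences for Sobolev spaces}
\label{sectionConsequences}

\subsection{Spaces of constrained vector fields}

\begin{proposition}
\label{propositionConsequences}
Let \(L(D)\) be cocanceling, with \(\ker L(\xi) \ne \{0\}\) for every \(\xi\). Let \(X\) be \(X_L\) or its subspace of fields with mean zero. Then \(X\) does not have the Dunford--Pettis property. If \(L(D)\) is cocanceling with an exponent \(s > 2\), then \(X\) has a complemented subspace isomorphic to \(\ell^2\).
\end{proposition}

\begin{proof}
By proposition~\ref{propositionExponent}, theorem~\ref{theoremPaley} applies with some finite \(q\). Let \(\lambda_j(f) = \int_{\T^n} f \cdot b_j\). The map \(P : f \mapsto (\lambda_j(f))_j\) is bounded from \(X\) to \(\ell^q\). The \(\lambda_j\) are the images under \(P^*\) of the coordinate functionals of \(\ell^q\), so they form a weakly null sequence in \(X^*\). The sequence \((b_j)\) is weakly null in \(L^2\), hence in \(X\). Since \(\lambda_j(b_j) = 1\), the Dunford--Pettis property fails.

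If \(s > 2\), we can take \(q = 2\). The map \(a \mapsto \sum_j a_j b_j\) is bounded from \(\ell^2\) to \(X\) and is a right inverse of \(P\).
\end{proof}

In view of \eqref{eqCompatibility} and proposition~\ref{propositionGradient}, this proves theorem~\ref{theoremDP} and the first part of theorem~\ref{theoremHilbert}. It also shows that for \(n \ge 2\) the space of divergence-free fields in \(L^1(\T^n; \R^n)\) fails the Dunford--Pettis property.

\subsection{Elliptic operators}

\begin{proof}[Proof of theorem~\ref{theoremElliptic}]
Let \(L(D)\) be as in \eqref{eqCompatibility} and let \(E_0 = \bigcap_{\xi \ne 0} A(\xi)[V]\). If \(A(\xi)[V]\) does not depend on \(\xi\), then \(\dot{W}^{A,1}(\T^n)\) consists of the functions in \(L^1(\T^n; E_0)\) with mean zero, and it has the Dunford--Pettis property.

Otherwise \(\dim E_0 < \dim V\). As in \cite[\S 7.2]{VS}, the restriction \(\tilde{L}(D)\) of \(L(D)\) to \(E_0^\perp\) is cocanceling. For \(\xi \ne 0\), the kernel of \(\tilde{L}(\xi)\) has dimension \(\dim V - \dim E_0 > 0\). The pointwise orthogonal projection onto \(E_0^\perp\) is a projection of \(\dot{W}^{A,1}(\T^n)\) onto the fields of \(X_{\tilde{L}}\) with mean zero. By proposition~\ref{propositionConsequences}, the property fails.
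\end{proof}

The property thus fails for every elliptic operator with \(V \ne \{0\}\) that is canceling in the sense of \cite{VS}, such as the symmetric derivative for \(n \ge 2\).

\begin{remark}
Theorems~\ref{theoremDP} and \ref{theoremHilbert} remain true on every bounded Lipschitz domain \(U \subset \R^n\). Indeed, after a dilation of \(U\), there is \(\theta \in C^\infty_c(U)\) with \(\sum_{z \in \Z^n} \theta(\cdot + z)^2 = 1\). The maps \(u \mapsto \theta u\) and \(v \mapsto \sum_z (\theta v)(\cdot + z)\) show that \(W^{k,1}(\T^n)\) is isomorphic to a complemented subspace of \(W^{k,1}(U)\). The reverse relation follows from the existence of a bounded extension operator.
\end{remark}

\section{Necessity of the condition on the dimension}
\label{sectionNecessity}

We now prove the second part of theorem~\ref{theoremHilbert}. The aim is to show that when \(n \le 3\), no scheme can do what the iteration of section~\ref{sectionIteration} does for \(q = 2\). We follow the convex hull of the values of the partial sums, and we show that it has to grow too fast.

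\subsection{Homogeneous convex functions}
For \(\rho \in (0, \frac12)\), fix a nonnegative \(\phi_\rho \in C^\infty_c(B_\rho)\) with integral \(1\). For \(y \ne 0\), let
\[
 M_y = (1 + \rho^2) \id - \frac{y \otimes y}{\abs{y}^2}.
\]
In this section \(C_n\) denotes constants that depend only on \(n\). The constants \(C_\rho\) may also depend on \(\rho\) and, in proposition~\ref{propositionNecessity}, on \(\sup_j \norm{b_j}_{L^\infty}\).

\begin{lemma}
\label{lemmaConvex}
Let \(g : \R^n \to \R\) be convex, \(1\)-Lipschitz and positively homogeneous of degree \(1\), and let \(h = \phi_\rho * g\). Then \(0 \le \Delta h \le C_\rho\) and \(\int_{B_2} \Delta h \le C_n\). Moreover, if \(\abs{y} \ge 1\) and \(z \in \R^n\),
\[
 h(y+z) \le h(y) + \nabla h(y) \cdot z + \Delta h(y)\, (z \cdot M_y z) + C_\rho \abs{z}^3.
\]
\end{lemma}

\begin{proof}
The function \(h\) is convex and \(1\)-Lipschitz, and its second and third derivatives are bounded by \(C_\rho\). The first assertions follow from this and from the divergence theorem.

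The Hessian of \(g\) is a measure of the form \(H \Delta g\), where \(0 \le H \le \id\). Since \(\nabla g\) is homogeneous of degree \(0\), we have \(H(y') y' = 0\) for \(\Delta g\)-almost every \(y'\). If \(\abs{y' - y} \le \rho\) and \(t = z \cdot y/\abs{y}^2\), it follows that
\[
 z \cdot H(y') z \le \abs{z - t y'}^2 \le 2\abs{z - ty}^2 + 2\rho^2 \abs{z}^2 = 2\, z \cdot M_y z.
\]
Hence \(D^2 h(y)[z, z] \le 2 \Delta h(y)\, (z \cdot M_y z)\), and Taylor's formula concludes the proof.
\end{proof}

\subsection{Sequences of functionals with an upper $\ell^2$ estimate}
For \(b \in L^\infty(\T^n; \R^n)\), we write
\begin{gather*}
 \norm{b}_* = \sup \Bigl\{ \int_{\T^n} b \cdot \nabla u \st \norm{\nabla u}_{L^1} \le 1 \Bigr\}, \\
 [b]^2 = \sum_{\xi \in \Z^n \setminus \{0\}} \frac{\abs{\xi \cdot \widehat{b}(\xi)}^2}{\abs{\xi}^2}.
\end{gather*}
By Parseval's identity, \(\abs{\int_{\T^n} b \cdot \nabla v} \le [b]\, \norm{\nabla v}_{L^2}\).

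\begin{proposition}
\label{propositionNecessity}
Let \(n \in \{2, 3\}\), and let \((b_j)\) converge weakly-\(*\) to \(0\) in \(L^\infty(\T^n; \R^n)\). Assume that for every \(N\),
\[
 \norm{b_{j_1} + \dotsb + b_{j_N}}_* \le \sqrt{N}
 \qquad \text{whenever } N \le j_1 < \dotsb < j_N.
\]
Then \([b_j] \to 0\).
\end{proposition}

\begin{proof}
If not, there is a free ultrafilter on \(\N\) along which \([b_j]^2\) tends to some \(\eta > 0\). All limits in \(j\) are taken along this ultrafilter, and limits of functions are weak limits in \(L^2(\T^n)\).

\emph{Step 1: bounded representatives.} Fix \(N\) and let \(\tau = N^{-1/2}\). For \(\ell \in \{0, \dotsc, N\}\), let \(\mathcal{J}_\ell\) be the countable set of increasing \(\ell\)-tuples of integers not smaller than \(N\). For \(J \in \mathcal{J}_N\), the Hahn--Banach theorem provides a field \(Y_J\) such that
\begin{equation}
\label{eqYJ}
 \abs{Y_J} \le 1, \qquad \Div Y_J = \tau \sum_{j \in J} \Div b_j.
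\end{equation}
For shorter tuples we define, by downward induction, \(Y_J = \lim_j Y_{(J, j)}\). Since \(\lim_j b_j = 0\), the properties \eqref{eqYJ} hold for all these tuples. Set
\[
 g_\ell(x, y) = \sup_{J \in \mathcal{J}_\ell} y \cdot Y_J(x),
 \qquad
 h_\ell(x, \cdot) = \phi_\rho * g_\ell(x, \cdot).
\]
For almost every \(x\), lemma~\ref{lemmaConvex} applies to \(g_\ell(x, \cdot)\). Derivatives of \(h_\ell\) are always taken in \(y\).

\emph{Step 2: test fields.} Fix \(y\) in the annulus \(\mathcal{A} = \{1 \le \abs{y} \le 2\}\). Let \(v_j\) be the solution with mean zero of
\[
 \Div (M_y \nabla v_j) = \Div b_j,
\]
and let \(z_j = \nabla v_j\). By the Calder\'on--Zygmund theory, \(\norm{z_j}_{L^6} \le C_\rho\). Moreover \(z_j \to 0\) weakly, and so \(v_j \to 0\) strongly in \(L^2\). Define
\[
 \kappa = \lim_j z_j \cdot b_j, \qquad R = \lim_j \abs{z_j}^3.
\]
These functions depend on \(y\) and \(\rho\) but not on \(N\), and \(\int_{\T^n} R \le C_\rho\).

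We use an elementary case of the div-curl lemma \cite{Murat}. If the fields \(G_j\) are divergence-free and bounded in \(L^6\), then for every smooth \(\psi\),
\[
 \int_{\T^n} \psi\, z_j \cdot G_j = - \int_{\T^n} v_j\, \nabla \psi \cdot G_j \to 0,
\]
and thus \(\lim_j z_j \cdot G_j = 0\). We take \(G_j = M_y z_j - b_j\), and then \(G_j = Y_{(J, j)} - Y_J - \tau b_j\) with \(J \in \mathcal{J}_{\ell-1}\). Since \(\lim_j z_j \cdot Y_J = 0\), we obtain
\begin{equation}
\label{eqDivCurl}
 \lim_j z_j \cdot M_y z_j = \kappa, \qquad \lim_j z_j \cdot Y_{(J, j)} = \tau \kappa.
\end{equation}
In particular, \(\kappa \ge 0\).

\emph{Step 3: growth of \(h_\ell\).} Let \(\ell \in \{1, \dotsc, N\}\), let \(\gamma \in L^\infty(\T^n)\) be nonnegative, and let \(y' \in \R^n\). For \(J \in \mathcal{J}_{\ell-1}\) and \(j\) large, the definition of \(g_\ell\) gives
\[
 (y' + \gamma z_j) \cdot Y_{(J, j)} \le g_\ell(\cdot, y' + \gamma z_j).
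\]
We pass to the limit in \(j\) with \eqref{eqDivCurl}, and then take the supremum over \(J\). Almost everywhere,
\[
 g_{\ell-1}(\cdot, y') + \tau \gamma \kappa \le \lim_j g_\ell(\cdot, y' + \gamma z_j).
\]
Now integrate against \(\phi_\rho(y - y')\, dy'\). The integral commutes with the limit, because the maps \(y' \mapsto g_\ell(\cdot, y' + \gamma z_j) \in L^2\) are all \(1\)-Lipschitz. Omitting the argument \((\cdot, y)\), we get from lemma~\ref{lemmaConvex} and \eqref{eqDivCurl}
\[
 h_{\ell-1} + \tau \gamma \kappa \le \lim_j h_\ell(\cdot, y + \gamma z_j) \le h_\ell + \gamma^2 \kappa\, \Delta h_\ell + C_\rho \gamma^3 R.
\]
The choice \(\gamma = \tau/(2 + 2\Delta h_\ell)\) leads to
\begin{equation}
\label{ineqGrowth}
 \frac{\tau^2 \kappa}{4(1 + \Delta h_\ell)} \le h_\ell - h_{\ell-1} + C_\rho \tau^3 R.
\end{equation}

\emph{Step 4: summation.} Let \(D = N^{-1} \sum_{\ell=1}^N (1 + \Delta h_\ell)\). We sum \eqref{ineqGrowth} over \(\ell\), using \(N\tau^2 = 1\), the bound \(\abs{h_\ell} \le \frac52\), and the inequality between the harmonic and arithmetic means. This gives
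\[
 \kappa \le 4 D\, (5 + C_\rho \tau R).
\]
Since \(D \le C_\rho\), we deduce that
\[
 \int_{\T^n} \kappa\, dx \le 20 \int_{\T^n} D(x, y)\, dx + C_\rho \tau.
\]
By lemma~\ref{lemmaConvex}, \(\int_{\mathcal{A}} D(x, y)\, dy \le C_n\) for almost every \(x\). Integrating in \(y\) and letting \(N \to \infty\), we conclude that
\begin{equation}
\label{ineqKappa}
 \int_{\mathcal{A}} \Bigl(\int_{\T^n} \kappa\, dx\Bigr) dy \le C_n.
\end{equation}
On the other hand, by Parseval's identity,
\[
 \int_{\T^n} \kappa\, dx = \lim_j \sum_{\xi \ne 0} \frac{\abs{\xi \cdot \widehat{b_j}(\xi)}^2}{\xi \cdot M_y \xi}.
\]
These sums are Lipschitz functions of \(y \in \mathcal{A}\), uniformly in \(j\), so the limit commutes with the integral over \(\mathcal{A}\). By rotation invariance, the left-hand side of \eqref{ineqKappa} equals
\[
 \eta\, c_n \int_0^\pi \frac{\sin^{n-2} t}{\sin^2 t + \rho^2}\, dt
\]
for some \(c_n > 0\). Since \(n \le 3\), this tends to infinity as \(\rho \to 0\), which contradicts \eqref{ineqKappa}.
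\end{proof}

\subsection{Reflexive complemented subspaces}

\begin{proof}[Proof of the second part of theorem~\ref{theoremHilbert}]
For \(n = 1\) the space is isomorphic to \(L^1\), and the statement follows from the Dunford--Pettis property. Let \(n \in \{2, 3\}\) and
\[
 X = \{\nabla u \st u \in W^{1,1}(\T^n)\} \subset L^1(\T^n; \R^n).
\]
Since \(W^{1,1}(\T^n)\) is isomorphic to \(\R \oplus X\), it suffices to rule out a bounded projection \(P\) of \(X\) onto an infinite-dimensional reflexive subspace \(Z\).

Such a \(Z\) has cotype \(2\), as does every subspace of \(L^1\). It has nontrivial type by H.\thinspace P.\thinspace Rosenthal's theorem on reflexive subspaces of \(L^1\) \cite{Rosenthal}. By G.\thinspace Pisier's theorem \cite{Pisier}, it is \(K\)-convex, and so \(Z^*\) has type \(2\).

Take a normalized weakly null sequence \((\lambda_j)\) in \(Z^*\). After passing to a subsequence, it generates a spreading model, which is unconditional because the sequence is weakly null \cite{BL}. Together with type \(2\), this gives
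\[
 \norm{\lambda_{j_1} + \dotsb + \lambda_{j_N}} \le C \sqrt{N}
 \qquad \text{whenever } N \le j_1 < \dotsb < j_N.
\]
Represent \(\lambda_j \circ P\) by a bounded sequence \((b_j)\) in \(L^\infty(\T^n; \R^n)\). A subsequence has a weak-\(*\) limit, and this limit annihilates \(X\). Subtracting it, we can assume that \(b_j \to 0\) weakly-\(*\). Proposition~\ref{propositionNecessity}, applied to a multiple of this sequence, shows that \([b_j] \to 0\).

Choose \(\nabla u_j \in Z\) of norm \(1\) with \(\int_{\T^n} b_j \cdot \nabla u_j = 1\). As \(Z\) is reflexive, the sequence \((\nabla u_j)\) is equi-integrable. We now use the Lipschitz truncation (see \cite{AF}). Given \(t > 0\), the function \(u_j\) is \(Ct\)-Lipschitz on the set where the maximal function of \(\abs{\nabla u_j}\) is at most \(2t\). The complement of this set has measure at most \(C t^{-1} \int_{\{\abs{\nabla u_j} > t\}} \abs{\nabla u_j}\). A Lipschitz extension \(w_j\) from this set therefore satisfies
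\[
 \norm{\nabla w_j}_{L^\infty} \le Ct,
 \qquad
 \norm{\nabla u_j - \nabla w_j}_{L^1} \le C \int_{\{\abs{\nabla u_j} > t\}} \abs{\nabla u_j}.
\]
Hence
\[
 1 = \int_{\T^n} b_j \cdot \nabla u_j \le C t\, [b_j] + C \sup_i \int_{\{\abs{\nabla u_i} > t\}} \abs{\nabla u_i}.
\]
Letting \(j \to \infty\) and then \(t \to \infty\), we reach a contradiction.
\end{proof}

The proof of proposition~\ref{propositionNecessity} averages over all directions \(y\), which is natural because every vector lies in the range of the symbol of the gradient. This is no longer so for higher derivatives, and we have not settled the following case.

\begin{openproblem}
Let \(n \in \{2, 3\}\) and \(k \ge 2\). Is every reflexive complemented subspace of \(W^{k,1}(\T^n)\) finite-dimensional?
\end{openproblem}

\end{document}
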